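\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[lmargin=32mm,rmargin=32mm,tmargin=32mm,bmargin=32mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\slope}{slope}
\newcommand{\eps}{\varepsilon}
\renewcommand{\baselinestretch}{1.12}

\begin{document}

\title[Empty Hexagons and Visible Cliques]{Every Large Point Set contains Many Collinear Points or an Empty Hexagon and a Big Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every integer $\ell$, every sufficiently large finite set of points in the plane contains $\ell$ collinear points or an empty hexagon. This strengthens the empty pentagon theorem of Abel et al.\ and solves their open problem. We also prove the ``big line or big clique'' conjecture of K\'ara, P\'or, and Wood in full. Both results follow from one theorem: a large set with no $\ell$ collinear points has two large mutually avoiding subsets whose joint convex hull contains no further point of the set.
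\end{abstract}

\maketitle

\section{Introduction}

Ramsey-type arguments find highly structured subsets in any large planar point set, but they give no control over the points that they discard. This is a real obstacle when the desired configuration has to be empty, and more so when collinear points are allowed. In this paper we find a large, structured and empty configuration in every large set with a bounded number of points on each line. We then read off consequences for empty polygons and for visibility.

\subsection{Definitions}

Throughout, $P$ is a finite set of points in the plane, and $\conv$ denotes convex hull. A set with no three collinear points is in \emph{general position}. A finite set is in \emph{convex position} if it lies on the boundary of its convex hull, and in \emph{strictly convex position} if all its points are corners (extreme points) of the hull.

A set $I\subseteq P$ is an \emph{island} of $P$ if $\conv(I)\cap P=I$. Equivalently, $I$ is the intersection of $P$ with a convex set. A \emph{$k$-hole} is an island of $k$ points in strictly convex position. For $k=3,5,6$ we speak of an \emph{empty triangle}, \emph{pentagon} or \emph{hexagon}. Two points of $P$ are \emph{visible} if they form an island, that is, if no point of $P$ lies between them. Two disjoint sets, each with at least two points, are \emph{mutually avoiding} if no line through two points of either set meets the convex hull of the other.

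Let $\tow_0(x):=x$ and $\tow_{i+1}(x):=2^{\tow_i(x)}$. All constants in $O(\cdot)$ notation are absolute.

\subsection{Empty Polygons}

For sets in general position it is known exactly which holes are unavoidable. Harborth \cite{Harborth} showed that ten points force an empty pentagon, and Horton \cite{Horton} constructed arbitrarily large sets with no $7$-hole. Gerken \cite{Gerken} and Nicol\'as \cite{Nicolas} proved that large sets contain an empty hexagon, and Heule and Scheucher \cite{HS} determined that the threshold is $30$ points.

Abel et al.\ \cite{Abel} allowed collinearities. Their main theorem says that every sufficiently large set contains $\ell$ collinear points or an empty pentagon. Bar\'at et al.\ \cite{Barat} reduced the number of points required from doubly exponential in $\ell$ to $328\ell^2$. Both papers leave the corresponding statement for hexagons open. To our knowledge it was not known for any $\ell\geq4$. We prove it in Section~\ref{sec:hex}.

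\begin{theorem}\label{thm:hex}
For every integer $\ell\geq3$, every finite set of at least $\tow_4(\ell^{O(1)})$ points in the plane contains
\begin{itemize}
\item $\ell$ collinear points, or
\item a $6$-hole.
\end{itemize}
\end{theorem}

By Horton's construction, $6$ cannot be replaced by $7$. The proof does not use the results of Gerken and Nicol\'as, so the case $\ell=3$ is a new proof of the empty hexagon theorem. Our bound is very large, and for pentagons the bound in \cite{Barat} remains far better.

\subsection{Big Line or Big Clique Conjecture}

K\'ara, P\'or, and Wood \cite{KPW} conjectured that every sufficiently large finite set contains $\ell$ collinear points or $k$ pairwise visible points, and they proved this for $k\leq4$. The empty pentagon theorem \cite{Abel} gives the case $k=5$. Bonnet \cite{Bonnet} recently settled the case $(k,\ell)=(6,4)$, and Cambie \cite{Cambie} showed that $880$ points suffice there. Bhattacharya et al.\ \cite{Bhatt} found, for $\ell=4$, seven points with at most one non-visible pair. As far as we know, all other cases with $k\geq6$ and $\ell\geq4$ were open. Theorem~\ref{thm:hex} gives $k=6$ for every $\ell$, but our method proves the whole conjecture.

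\begin{theorem}\label{thm:clique}
For all integers $k\geq2$ and $\ell\geq3$, every finite set of at least $\tow_{O(\log k)}(\ell)$ points in the plane contains
\begin{itemize}
\item $\ell$ collinear points, or
\item $k$ pairwise visible points.
\end{itemize}
\end{theorem}

The statement is false for infinite sets \cite{PW}. It also becomes false if the $k$ points are required to form an island \cite{LNS}.

\subsection{Mutually Avoiding Sets}

Aronov et al.\ \cite{Aronov} proved that any $n$ points in general position include two mutually avoiding sets of size $\Omega(\sqrt n)$. Other points may lie between those sets. The following theorem, proved in Section~\ref{sec:islands}, excludes such points and is the source of all our results.

\begin{theorem}\label{thm:island}
For all integers $k\geq2$ and $\ell\geq3$, every finite set $P$ of at least $\tow_4((k\ell)^{O(1)})$ points in the plane contains
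\begin{itemize}
\item $\ell$ collinear points, or
\item mutually avoiding sets $X$ and $Y$, each of size $k$, such that $X\cup Y$ is an island of $P$.
\end{itemize}
\end{theorem}

Let $X$ and $Y$ be as in the second outcome. Their convex hulls contain no point of the other set, so $X$ and $Y$ are themselves islands. For distinct $x,x'\in X$, the orientation of $(y,x,x')$ is non-zero and is the same for all $y\in Y$. Hence $X$ has a \emph{radial order} $x_1,\dots,x_k$, in which $(y,x_i,x_j)$ is positively oriented whenever $i<j$ and $y\in Y$. The same holds for $Y$.

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Consider only sets with no $\ell$ collinear points. Any set of two or more points has a visible pair. Suppose that $b$ points force $k$ pairwise visible points. Apply Theorem~\ref{thm:island} to a set $P$ of at least $\tow_4((b\ell)^{O(1)})$ points, obtaining $X$ and $Y$ of size $b$. Each contains $k$ points that are pairwise visible within it, and hence in $P$, because $X$ and $Y$ are islands. A point of $P$ between $x\in X$ and $y\in Y$ would belong to $X\cup Y$, which mutual avoidance forbids. Thus $P$ has $2k$ pairwise visible points. The theorem follows after $O(\log k)$ doublings.
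\end{proof}

Theorem~\ref{thm:island} also proves a conjecture of B\'ar\'any; see \cite[Conjecture~1]{BMR}.

\begin{corollary}
For every $k$, every sufficiently large finite set in general position in the plane has $k$ empty triangles with a common edge.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:island} with $\ell=3$, and let $y\in Y$. The triangle $x_1x_2y$ contains no other point of $X$, by the radial order. It contains no other point $y'$ of $Y$, since the line $yy'$ misses the segment $x_1x_2$.
\end{proof}

Most of the work lies in a statement about sets in general position. For $Y\subseteq P$, call a point $z\in P$ \emph{$M$-close} to $Y$ if $\conv(Y\cup\{z\})$ contains at most $M$ points of $P$.

\begin{proposition}\label{prop:close}
For all integers $T\geq m\geq2$, every finite set $P$ of at least $\tow_3(O(T^2))$ points in general position has a subset $Y$ of size $m$ such that at least $T$ points of $P$ are $15m$-close to $Y$.
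\end{proposition}

The point is that $15m$ does not depend on $T$. To prove the proposition, we cut the dual line arrangement into cells, each crossed by a bounded number of lines. If a typical cell has no six pairwise crossing lines, then $Y$ is found by counting (Section~\ref{sec:dual}). Otherwise, for many pairs $p,q$, the slopes of the lines from $p$ to the other points are distributed symmetrically about the slope of $pq$, up to a constant factor and at every scale (Section~\ref{sec:close}). This forces some point to see other points in nearly every direction, after an affine map (Sections~\ref{sec:line} and~\ref{sec:close}). We begin by showing that such a point also yields $Y$.

\section{Surrounded Points}

A point $p\in P$ is \emph{$\delta$-surrounded} if every open sector with apex $p$ and angle $\delta$ meets $P$. The \emph{distortion} of an invertible linear map is the ratio of its larger to its smaller singular value. Distortion is submultiplicative. A map of distortion $\kappa$ enlarges angles by a factor of at most $\kappa$, so it sends a $\delta$-surrounded point to a $\kappa\delta$-surrounded point.

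Let $Q$ be a finite set of non-zero vectors, with lengths $\nu_1\leq\nu_2\leq\cdots$. Say that $Q$ is \emph{$(j,\theta)$-flat} if its $j$ shortest vectors (for some way of breaking ties) lie within distance $\theta\nu_j$ of a line through the origin. The next proof enlarges a thin cluster by applying linear maps repeatedly. This idea comes from the work of Solan, Solomon, and Weiss \cite{SSW} on Danzer sets.

\begin{lemma}\label{lem:flat}
Let $M\geq2$ and $1/\eps\geq2$ be integers, and let $B:=4M^2/\eps^2$. Every finite set $Q$ of at least $M$ non-zero vectors has an $(M,\eps)$-flat image under a linear map of distortion at most $2^{2B^M}$.
\end{lemma}

\begin{proof}
For $1\leq j\leq M$, let $L_j:=B^{M+1-j}$ and $\theta_j:=2^{-L_j}$. Then $\theta_1<\dots<\theta_M\leq\eps$, and $Q$ is trivially $(1,\theta_1)$-flat. Since $\sum_jL_j\leq2B^M$, it suffices to prove the following. If $Q$ is $(j,\theta_j)$-flat with $j<M$, then some map of distortion at most $2^{L_j}$ makes $Q$ either $(M,\eps)$-flat or $(h,\theta_h)$-flat for some $h$ with $j<h\leq M$.

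Rotate and scale so that $\nu_j=1$ and the relevant line is the $x$-axis. Put $L:=L_j$. For $0\leq i\leq L$, let $Q_i$ be the image of $Q$ under $(x,y)\mapsto(x,2^iy)$, and let $\Phi_i$ be the sum of the squared lengths of the $M$ shortest vectors of $Q_i$. Thus $\Phi_0\geq1$.

We may assume that no $Q_i$ is $(M,\eps)$-flat. Then one of the $M$ shortest vectors $(x,y)$ of $Q_i$ has $y^2>\eps^2\Phi_i/M$. Halving the second coordinates of these $M$ vectors gives
$$\Phi_{i-1}\leq\Bigl(1-\frac{3\eps^2}{4M}\Bigr)\Phi_i\leq2^{-\eps^2/M}\,\Phi_i\qquad(1\leq i\leq L).$$
Hence $\Phi_L\geq2^{L\eps^2/M}=2^{4ML_{j+1}}$.

Now let $\nu_1\leq\nu_2\leq\cdots$ denote the lengths in $Q_L$. The images of the original $j$ vectors have both coordinates in $[-1,1]$, so $\nu_j^2\leq2$. Therefore
$$(\nu_M/\nu_j)^2\geq\frac{\Phi_L}{2M}\geq2^{2ML_{j+1}}=\theta_{j+1}^{-2M}.$$
It follows that $\nu_{h-1}\leq\theta_{j+1}\nu_h\leq\theta_h\nu_h$ for some $h$ with $j<h\leq M$. The line spanned by the $h$-th shortest vector shows that $Q_L$ is $(h,\theta_h)$-flat.
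\end{proof}

\begin{lemma}\label{lem:surround}
For all integers $T\geq m\geq2$ there is $\delta\in(0,1)$, with $1/\delta\leq\tow_2(O(T^2))$, such that the following holds. If $P$ has a $\delta$-surrounded point, then at least $T$ points of $P$ are $(2m+2)$-close to some $m$-element subset of $P$.
\end{lemma}

\begin{proof}
Let $M:=2m$ and $\eps:=16^{-T}/4$. With $B$ as in Lemma~\ref{lem:flat}, let $\delta:=2^{-2B^M}\eps/M$. Place the surrounded point $p$ at the origin and apply Lemma~\ref{lem:flat} to $P\setminus\{p\}$. Affine maps preserve closeness. So we may assume that $p$ is $(\eps/M)$-surrounded, and that there is a set $W\subseteq P$, consisting of $p$ and $M$ other points, such that
\begin{itemize}
\item $W$ lies in the closed unit disc and in the strip $|y|\leq\eps$, and
\item $P\setminus W$ is disjoint from the open unit disc.
\end{itemize}
After reflecting if necessary, there is a set $Y\subseteq W$ of $m$ points with $x\geq0$. Since $\conv(Y)\setminus Y$ lies in the open disc, $\conv(Y)$ misses $P\setminus W$.

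Fix $i\in\{1,\dots,T\}$. The sector $\{(-a,a\alpha):a>0,\ 16^{-i}<\alpha<2\cdot16^{-i}\}$ has angle at least $2\eps$, so it contains at least $M+1$ points of $P$. Let $z=(-a,a\alpha)$ be one that is not in $W$. Note that $4\eps<\alpha<\frac18$ and $a>\frac12$.

Choose $r\in(P\setminus W)\cap\conv(Y\cup\{z\})$ with $\conv(Y\cup\{r\})$ minimal under inclusion. As $r$ is a corner of this hull, minimality implies that the hull contains no other point of $P\setminus W$. Hence $r$ is $(M+2)$-close to $Y$. It remains to show that different values of $i$ give different points $r$.

The point $r=(x_r,y_r)$ lies on a segment $wz$ with $w\in\conv(Y)$, and $r\neq w$. The function $g(x,y):=y+\alpha x$ vanishes at $z$ and satisfies $-\eps\leq g\leq\eps+\alpha$ at $w$. So it satisfies these bounds on the whole segment. In particular, the point $w'$ of the segment with $x=-\frac12$ has $|y|<\frac14$. Thus the segment $ww'$, apart from $w$, lies in the open unit disc, and so $x_r<-\frac12$. Consequently
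$$\frac{y_r}{|x_r|}=\alpha+\frac{g(r)}{|x_r|}\in[\alpha-2\eps,\,3\alpha+2\eps]\subseteq\bigl(\tfrac12\cdot16^{-i},\,8\cdot16^{-i}\bigr).$$
The intervals on the right are disjoint for distinct $i$.
\end{proof}

\section{Points on a Line}\label{sec:line}

In this section $S$ is a finite set of real numbers. Later it will be a set of slopes.

Fix an integer $N\geq1$, a real number $c>0$, and a subset $R\subseteq S$. A point $v\in S$ is \emph{near} $R$ if, for some $r\in R$, the closed interval between $v$ and $r$ contains at most $N$ points of $S$. It is \emph{$R$-sparse} if it is near $R$ and some closed bounded interval $J$ with $v$ as an endpoint satisfies
$$|R\cap J|+1<c\,|S\cap J|.$$
The following is a discrete form of the Hardy--Littlewood maximal inequality.

\begin{lemma}\label{lem:maximal}
At most $4Nc|S|$ points of $S$ are $R$-sparse.
\end{lemma}

\begin{proof}
Consider the $R$-sparse points that are the left endpoint of such an interval $J$. Repeatedly take the least of these points that is not yet covered, and select its interval. The selected intervals are disjoint and cover all these points. In a selected interval $J$, at most $(2N-1)|R\cap J|$ points are near $R\cap J$, and at most $2N-2$ points are near $R\setminus J$. The total is less than $2Nc|S\cap J|$. Summing over $J$ gives at most $2Nc|S|$ points. Right endpoints are handled in the same way.
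\end{proof}

For $0<\gamma\leq1$, a point $v\in S$ is \emph{$\gamma$-symmetric} if for every $\sigma>0$, each of the numbers $|S\cap[v-\sigma,v]|$ and $|S\cap[v,v+\sigma]|$ is at least $\gamma$ times the other. The next lemma says that a set of symmetric points with gaps at every scale must be small. It is analogous to the fact that porous sets are null for doubling measures.

\begin{lemma}\label{lem:porous}
Let $v_1<\dots<v_t$ be $\gamma$-symmetric points of $S$, where $t\geq2$, and let $s$ be a positive integer. Suppose that whenever $a<b$, there is an index $i$ with $a\leq i<b$ and $v_{i+1}-v_i\geq2^{-s}(v_b-v_a)$. Then
$$t\ln(t/2)\leq8\,(2/\gamma)^{2s}\,|S|.$$
\end{lemma}

\begin{proof}
Let $\Lambda:=(2/\gamma)^{2s}$ and $w_i:=|S\cap[v_i,v_{i+1}]|$. Then $\sum_iw_i\leq2|S|$. Given $a<b$, choose $i$ with $a\leq i<b$ to maximise $d:=v_{i+1}-v_i$. We first show that
\begin{equation}\label{eq:weight}
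b-a+1\leq2\Lambda w_i.
\end{equation}

Put $e:=v_{i+1}$ and $u_0:=v_i$. Given $u_j$, let $u_{j+1}$ be the least of the points $v_a,\dots,v_i$ that lies in $[2u_j-e,u_j]$. Since $u_j$ is $\gamma$-symmetric,
$$|S\cap[u_{j+1},e]|\leq(1+1/\gamma)\,|S\cap[u_j,e]|\leq(2/\gamma)\,|S\cap[u_j,e]|.$$
Suppose that $u_{j+1}\neq v_a$, and let $u$ be its predecessor among $v_a,\dots,v_i$. Then $u<2u_j-e$. Also $u_{j+1}-u\leq d\leq e-u_{j+1}$, so $u_{j+2}\leq u$. Hence $e-u_{j+2}>2(e-u_j)$. Since $e-u_0=d\geq2^{-s}(v_b-v_a)$, it follows that $u_{2s}=v_a$. Therefore $|S\cap[v_a,v_{i+1}]|\leq\Lambda w_i$. The mirror argument gives $|S\cap[v_i,v_b]|\leq\Lambda w_i$, and \eqref{eq:weight} follows.

For each integer $j$ with $1\leq j\leq t/2$, the sequence $v_1,\dots,v_t$ contains $j$ disjoint blocks of $\lfloor t/j\rfloor\geq2$ consecutive points. By \eqref{eq:weight}, the $j$-th largest of the $w_i$ is at least $\lfloor t/j\rfloor/(2\Lambda)\geq t/(4\Lambda j)$. Summing over $j$ gives $2|S|\geq\frac{t}{4\Lambda}\ln(t/2)$.
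\end{proof}

\section{The Dual Arrangement}\label{sec:dual}

In this section and the next, $P$ is a set of $n$ points in general position, and the lines spanned by $P$ are non-vertical and have distinct slopes. A small perturbation achieves the last two conditions without changing the islands of a set in general position.

The \emph{dual line} of $p=(a,b)\in P$ is $p^*:=\{(t,u):u=b-at\}$. Any two dual lines $p^*$ and $q^*$ cross, in a \emph{vertex} whose abscissa is $\slope(pq)$. Each vertex is on exactly two dual lines, and distinct vertices have distinct abscissas. The line $p^*$ meets a vertical segment $\{t\}\times[u_1,u_2]$ exactly when $p$ lies in the strip $u_1\leq y-tx\leq u_2$. Thus the points whose dual lines meet a given vertical segment form an island.

\begin{lemma}\label{lem:cell}
Let $m\geq2$, $N\geq1$ and $T\geq1$ be integers, and let $M:=15m$. Let $\Delta$ be an open triangle that meets at most $N$ dual lines and contains at least $N(3M^2+2mT^2)$ vertices. If no six dual lines cross pairwise in $\Delta$, then at least $T$ points of $P$ are $M$-close to some $m$-element subset of $P$.
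\end{lemma}

\begin{proof}
Each dual line that meets $\Delta$ cuts out a chord. Assign the chord to a corner $o$ of $\Delta$ such that its endpoints differ from $o$ and lie one on each of the two closed sides at $o$. Order the chords assigned to $o$ by comparing, coordinatewise, the distances from $o$ to their two endpoints. Two such chords are incomparable exactly when they cross in $\Delta$. By Dilworth's theorem, they can be partitioned into five chains. So the lines meeting $\Delta$ fall into $15$ \emph{families}, with no two lines of a family crossing in $\Delta$.

Let $D(t)$ be the set of dual lines that meet $\Delta$ at abscissa $t$. Each line meeting $\Delta$ belongs to $D(t)$ for an open interval of values of $t$. The endpoints of these intervals split the real line into at most $4N+1$ points and open intervals, on each of which $D(t)$ is constant. Call a vertex in $\Delta$ with abscissa $t$ \emph{wide} if $|D(t)|\geq M$. At most $(4N+1)\binom M2\leq3NM^2$ vertices in $\Delta$ are not wide, so at least $2mNT^2$ are wide.

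For each family and each $t$, list the members of the family in $D(t)$ from bottom to top. A \emph{run} is a set of $m$ lines that are consecutive in one of these lists. As $t$ increases, the lists start empty and change only by insertions and deletions, of which there are at most $2N$ in total. Each insertion or deletion creates at most $m$ new runs. Hence there are at most $2mN$ runs.

Through each wide vertex $p^*\cap q^*$, draw a vertical segment in $\Delta$ that meets exactly $M$ dual lines. At least $m$ of these lines are in one family, so they include a run, which is dual to some set $Y\subseteq P$. Now $Y\cup\{p,q\}$ lies in an island of size $M$, so $p$ and $q$ are both $M$-close to $Y$. Some run arises in this way from at least $T^2$ different pairs $\{p,q\}$, and these pairs involve at least $T$ points.
\end{proof}

We use the cutting lemma of Chazelle and Friedman \cite{CF}; see also \cite[Chapter~4]{Matousek}. It states that for any $n$ lines and $1<r<n$, the plane can be subdivided into $O(r^2)$ possibly unbounded triangles, the interior of each meeting at most $n/r$ of the lines. Take $r=n/N$, intersect the pieces with a large triangle containing all the vertices, and triangulate them. This gives the following form.

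\begin{lemma}[\cite{CF}]\label{lem:cutting}
There is a positive integer $C$ such that whenever $1<N<n$, the vertices can be covered by at most $Cn^2/N^2$ closed triangles, the interior of each of which meets at most $N$ dual lines.
\end{lemma}

\section{Sets with Many Close Points}\label{sec:close}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
Let $M:=15m$. Take $C$ from Lemma~\ref{lem:cutting} and $\delta$ from Lemma~\ref{lem:surround}, and put
$$N:=8C(3M^2+2mT^2),\quad K:=12N^2,\quad c:=\frac1{4NK^2},\quad s:=2\lceil\log_2(10/\delta)\rceil.$$
Assume that
\begin{equation}\label{eq:n}
n>\frac{2K}{c}\exp\Bigl(\frac{8K}{c}\,(2/c^2)^{2s}\Bigr).
\end{equation}
Since $K$ and $1/c$ are $T^{O(1)}$ and $s\leq2^{O(T^2)}$, the right-hand side is at most $\tow_3(O(T^2))$. By Lemma~\ref{lem:surround}, we may assume that no affine image of $P$ has a $\delta$-surrounded point.

Use vertical lines to split $P$ into $K$ \emph{classes}, each of size at most $\lceil n/K\rceil$. For $p\in P$ and $X\subseteq P$, let
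$$S_p(X):=\{\slope(pq):q\in X\setminus\{p\}\}\qquad\text{and}\qquad S_p:=S_p(P).$$
Let $(p,q)$ be an ordered pair of distinct points of $P$, and let $v:=\slope(pq)$. The pair is \emph{sparse} if $v$ is $S_p(X)$-sparse in $S_p$ for some class $X$, with the parameters $N$ and $c$ above. The pair is \emph{balanced} if
\begin{enumerate}
\item[(i)] $v$ is $c^2$-symmetric in $S_p$, and
\item[(ii)] every closed bounded interval $J$ with endpoint $v$ and $|S_p\cap J|>1/c$ contains the slope from $p$ to some point of $P$ on its left, and the slope from $p$ to some point of $P$ on its right.
\end{enumerate}

\begin{claim}\label{claim:few}
For each $p\in P$, at most $n/K$ pairs $(p,q)$ are balanced.
\end{claim}

\begin{proof}
Suppose not. List the slopes of the balanced pairs $(p,q)$ in increasing order, and keep every $(1/c)$-th one, starting with the first. This gives $c^2$-symmetric points $v_1<\dots<v_t$ of $S_p$ with $t\geq cn/K$. By (ii), each interval $[v_i,v_{i+1}]$ contains slopes from $p$ to points on both sides of $p$.

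By \eqref{eq:n}, we have $t\ln(t/2)>8(2/c^2)^{2s}n$. So Lemma~\ref{lem:porous} provides $a<b$ such that $v_{i+1}-v_i<2^{-s}(v_b-v_a)$ whenever $a\leq i<b$. Let $\rho:=2^{s/2}\geq10/\delta$. Apply a vertical shear and a vertical scaling that turn the slope interval $[v_a,v_b]$ into $[-\rho,\rho]$. Consecutive slopes among $v_a,\dots,v_b$ now differ by less than $2/\rho$.

The directions whose slopes are not in $(-\rho,\rho)$ form two opposite arcs, each of angle less than $2/\rho$. An open sector with apex $p$ and angle $\delta$ meets at most one of these arcs. It therefore contains an open sector of angle at least $(\delta-2/\rho)/2\geq4/\rho$ that lies on one side of $p$ and has all its slopes in $(-\rho,\rho)$. These slopes form an open interval of length at least $4/\rho$, which contains some $[v_i,v_{i+1}]$. Hence the sector meets $P$. Thus $p$ is $\delta$-surrounded, which is a contradiction.
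\end{proof}

Call a vertex $p^*\cap q^*$ \emph{exceptional} if $p$ and $q$ are in the same class, or if $(p,q)$ or $(q,p)$ is sparse or balanced. At most $n^2/K$ pairs lie within a class. By Lemma~\ref{lem:maximal}, at most $nK\cdot4Ncn=n^2/K$ ordered pairs are sparse. Together with Claim~\ref{claim:few}, this shows that at most $3n^2/K=n^2/(4N^2)$ vertices are exceptional.

\begin{claim}\label{claim:six}
Let $\Delta$ be an open triangle that meets at most $N$ dual lines and contains no exceptional vertex. Then no six dual lines cross pairwise in $\Delta$.
\end{claim}

\begin{proof}
Suppose that $p_1^*,\dots,p_6^*$ cross pairwise in $\Delta$, where $p_1,\dots,p_6$ are ordered from left to right. These points lie in distinct classes $X_1,\dots,X_6$. For distinct $i,j,h$, the segment of $p_i^*$ between $p_j^*$ and $p_h^*$ lies in $\Delta$, so it contains at most $N$ vertices. Hence $\slope(p_ip_j)$ is near $S_{p_i}(X_h)$ in $S_{p_i}$. Since $(p_i,p_j)$ is not sparse,
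\begin{equation}\label{eq:dense}
c\,|S_{p_i}\cap J|\leq1+|S_{p_i}(X_h)\cap J|
\end{equation}
for every closed bounded interval $J$ with endpoint $\slope(p_ip_j)$.

Put $p:=p_2$ and $q:=p_5$. The vertical line through the midpoint of $pq$ has all of $X_3$ on its left or all of $X_4$ on its right. Our definitions are invariant under reflection in a vertical line, so assume the former. We show that $(p,q)$ is balanced, which is a contradiction. Condition (ii) follows from \eqref{eq:dense} with $h=1$ and $h=3$.

For (i), translate, shear vertically and scale so that $p=(0,0)$ and $q=(1,0)$. Let $\sigma>0$, and let $J$ be either $[0,\sigma]$ or $[-\sigma,0]$. A point $r=(x,y)\in X_3$ has $0<x\leq\frac12$, and
$$\slope(qr)=-\frac{x}{1-x}\,\slope(pr).$$
So $\slope(pr)\in J$ implies $\slope(qr)\in-J$. Counting also $\slope(qp)=0$, we obtain from \eqref{eq:dense} that
$$c\,|S_p\cap J|\leq1+|S_p(X_3)\cap J|\leq|S_q\cap(-J)|.$$
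A point $r=(x,y)\in X_6$ has $x>1$, and
$$\slope(pr)=\frac{x-1}{x}\,\slope(qr).$$
So $\slope(qr)\in-J$ implies $\slope(pr)\in-J$, and in the same way
$$c\,|S_q\cap(-J)|\leq1+|S_q(X_6)\cap(-J)|\leq|S_p\cap(-J)|.$$
Thus $|S_p\cap(-J)|\geq c^2|S_p\cap J|$ for both choices of $J$, which is (i).
\end{proof}

Take the triangles given by Lemma~\ref{lem:cutting}. A vertex on the boundary of a triangle is either a corner or an endpoint of a chord cut out by a dual line. So each boundary contains at most $2N+3\leq3N$ vertices, and all the boundaries together contain at most $3Cn^2/N\leq n^2/8$. There are $\binom n2\geq3n^2/8$ vertices, so at least $n^2/4$ of them are interior to the triangles.

Each open triangle contains at most $N^2/2$ vertices. Hence those containing an exceptional vertex account for at most $n^2/8$ vertices. Therefore some open triangle $\Delta$ contains no exceptional vertex and contains at least
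$$\frac{n^2/8}{Cn^2/N^2}=\frac{N^2}{8C}=N(3M^2+2mT^2)$$
vertices. By Claim~\ref{claim:six}, Lemma~\ref{lem:cell} applies to $\Delta$ and completes the proof.
\end{proof}

\section{Mutually Avoiding Islands}\label{sec:islands}

We now allow collinear points again. An \emph{extension} of an island $I$ is a point $z\in P\setminus I$ for which $I\cup\{z\}$ is an island. We use two elementary facts.

\begin{enumerate}
\item[(a)] If $I\subsetneq I'$ are islands, then $I'$ contains an extension of $I$. Indeed, choose $z\in I'\setminus I$ with $\conv(I\cup\{z\})$ minimal under inclusion.
\item[(b)] If $A$ is finite, $y\in A$ and $r\in\conv(A)$, then $r$ is in the convex hull of $y$ and at most two other points of $A$. Indeed, if $r\neq y$, follow the ray from $y$ through $r$ to its last point in $\conv(A)$.
\end{enumerate}

\begin{lemma}\label{lem:extend}
Let $m\geq2$, $\ell\geq3$ and $D\geq2$ be integers, and let $H:=15m+(m+1)\ell$ and $T:=HD^H+1$. If $P$ has at least $\tow_3(O(T^2))$ points and no $\ell$ of them are collinear, then some island $Y$ with $m\leq|Y|\leq H$ has at least $D$ extensions.
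\end{lemma}

\begin{proof}
Perturb $P$ into general position, so slightly that a point interior to the convex hull of a subset remains interior to it. Apply Proposition~\ref{prop:close} and undo the perturbation. We obtain a set $Y_0\subseteq P$ of size $m$, and $T$ points $z$ such that the interior of $\conv(Y_0\cup\{z\})$ contains at most $15m$ points of $P$. The boundary of this hull is covered by $m+1$ lines, so it contains at most $(m+1)\ell$ points of $P$. Hence each of these $T$ points lies in an island of size at most $H$ that contains $Y_0$.

By (a), each such island is obtained from the island $\conv(Y_0)\cap P$ by successively adding extensions. If the lemma fails, there are at most $1+D+\dots+D^{H-m}\leq D^H$ such islands. They cover at most $HD^H<T$ points, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:island}]
Assume that $P$ has no $\ell$ collinear points. Apply Lemma~\ref{lem:extend} with $m:=k^3$ and $D:=\ell H^2+kH^4$. Here $T\leq2^{(k\ell)^{O(1)}}$, so $\tow_4((k\ell)^{O(1)})$ points suffice. Let $Y$ be the resulting island. The lines spanned by $Y$ contain at most $\ell H^2$ points of $P$, and their complement has at most $H^4$ connected components. So one component $\Gamma$, an open convex set, contains a set $Z$ of $k$ extensions of $Y$.

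\begin{claim}
Every point $r\in P\cap\conv(Y\cup Z)$ outside $Y$ lies in $\Gamma$.
\end{claim}

\begin{proof}
Let $\lambda$ be a line spanned by $Y$, and let $y\in Y\cap\lambda$. By (b), either $r\in\conv(\{y\}\cup Z)$, or $r\in\conv(Y\cup\{z\})$ for some $z\in Z$. In the second case $r=z$, because $z$ is an extension. In both cases $r$ lies strictly on the same side of $\lambda$ as $Z$.
\end{proof}

Apply (a) $k$ times within the island $P\cap\conv(Y\cup Z)$. This gives a set $X\subseteq\Gamma$ of size $k$ such that $X\cup Y$ is an island. All points $x\in X$ lie in $\Gamma$ and outside $\conv(Y)$, so they see $Y$ in the same strict radial order. Take $k^2$ disjoint blocks of $k$ consecutive points in this order. From any $x\in X$, the blocks occupy disjoint ranges of directions within an angle less than $\pi$. Hence a line through $x$ meets the convex hull of at most one block. Since $X$ spans fewer than $k^2$ lines, some block $Y'$ has a convex hull that meets none of them. The lines spanned by $Y'$ miss $\Gamma$, which contains $\conv(X)$. Thus $X$ and $Y'$ are mutually avoiding.

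It remains to check that $X\cup Y'$ is an island. Otherwise $\conv(X\cup Y')$ contains a point $r\in Y\setminus Y'$. Fix $y\in Y'$. By (b), either $r\in\conv(\{y\}\cup X)$, or $r\in\conv(Y'\cup\{x\})$ for some $x\in X$. The first case is impossible, since $X$ lies strictly on one side of the line $ry$. In the second case, $r$ lies between the first and last points of $Y'$ in the radial order, so $r\in Y'$. This contradiction completes the proof.
\end{proof}

\section{Empty Hexagons}\label{sec:hex}

As in Horton's sets, the hexagon will consist of two chains of three points that face each other.

\begin{lemma}\label{lem:convex}
If $P$ has no $\ell$ collinear points and has an island $X$ of at least $5\ell$ points in convex position, then $P$ contains a $6$-hole.
\end{lemma}

\begin{proof}
Each side of $\conv(X)$ contains fewer than $\ell$ points, so $X$ has at least six corners. Among the six-point subsets of $X$ in strictly convex position, take one whose hull has least area. No point of $P$ is interior to this hexagon. A further point of $P$ on one of its sides could replace an endpoint of that side and reduce the area. So the hexagon is empty.
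\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
Assume that $P$ has no $\ell$ collinear points. Apply Theorem~\ref{thm:island} with $k:=5\ell$, and let $x_1,\dots,x_k$ and $y_1,\dots,y_k$ be the radial orders of $X$ and $Y$.

First suppose that no triple $(x_{i-1},x_i,x_{i+1})$ is positively oriented. Choose coordinates with $y_1$ at the origin and $X$ in the open upper half-plane. The projective map $(a,b)\mapsto(a/b,1/b)$ of this half-plane preserves segments and multiplies all orientations by the same sign. The images of $x_1,\dots,x_k$ have strictly monotone first coordinates, and the path through them never turns in two different directions. So they lie on the graph of a convex or concave function. Hence $X$ is in convex position, and Lemma~\ref{lem:convex} gives a $6$-hole. The same argument applies to $Y$.

We may therefore choose $i$ and $j$ such that $(x_{i-1},x_i,x_{i+1})$ and $(y_{j-1},y_j,y_{j+1})$ are positively oriented. Consider the sequence
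$$x_{i-1},\ x_i,\ x_{i+1},\ y_{j-1},\ y_j,\ y_{j+1}.$$
Every three of its terms, taken in order, are positively oriented. For triples that meet both $X$ and $Y$, this is the definition of the radial orders. Thus the sequence lists the corners of a strictly convex hexagon anticlockwise.

If $a<i-1$, then $(y_{j+1},x_{i-1},x_a)$ is negatively oriented, so $x_a$ lies strictly beyond the side $y_{j+1}x_{i-1}$. If $a>i+1$, then $(x_{i+1},y_{j-1},x_a)$ is negatively oriented, so $x_a$ lies strictly beyond the side $x_{i+1}y_{j-1}$. By symmetry, the remaining points of $Y$ also lie outside the hexagon. Since $X\cup Y$ is an island, the six points form a $6$-hole.
\end{proof}

The bounds proved here are unlikely to be close to the truth. The $(\ell-1)\times(\ell-1)$ grid has no $\ell$ collinear points and no $5$-hole, and hence no $6$-hole. So more than $(\ell-1)^2$ points are needed in Theorem~\ref{thm:hex}, and we know of no lower bound of larger order.

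\medskip\noindent
\textbf{Open Problem.} Do $O(\ell^2)$ points always contain $\ell$ collinear points or a $6$-hole? For fixed $k$, is the threshold in Theorem~\ref{thm:clique} polynomial in $\ell$?

\end{document}
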